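# Ramanujan hyperbolic surfaces exist in every large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic surface has, for every sufficiently large $d$, a cover of degree $d$ with no new Laplace eigenvalue in $[0,\frac14+d^{-0.64}]$. In particular, closed hyperbolic surfaces with $\lambda_1>\frac14$ exist in every sufficiently large genus.

## 1. Introduction

All surfaces are orientable. Golubev and Kamber [GK] call a hyperbolic surface *Ramanujan* if its first nonzero Laplace eigenvalue satisfies $\lambda_1\ge\frac14$. They prove cutoff and optimal concentration of distances on Ramanujan surfaces of growing area, and note that such surfaces are not known to exist.

**Previous results.** For closed surfaces, $\limsup\lambda_1\le\frac14$ as the genus $g$ grows [Hu]. Selberg's conjecture would provide Ramanujan surfaces, but the Kim–Sarnak bound [KS] gives only $975/4096$. Hide and Magee [HM] constructed closed surfaces with $\lambda_1\to\frac14$. The bound $\frac14-o(1)$ was then proved for Weil–Petersson random surfaces [AM] and for the new spectrum of random covers of a closed surface [MPvH]. The strongest bounds, due to Hide, Macera and Thomas [HMT], are $\frac14-O(g^{-c})$ in both models.

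For graphs the exact threshold is attained [LPS, MSS, HPS, HMY]. By analogy, [GK] conjectured the existence of double covers with no new eigenvalue below $\frac14$. Hatcher and Petri [HP] disproved this in October 2026. They record that the existence of Ramanujan surfaces of arbitrarily large area is open.

**New results.** The *new* eigenvalues of a cover are those on functions whose sum over every fibre is zero.

**Theorem 1.** *Let $X$ be a closed connected hyperbolic surface. For every sufficiently large $d$, there is a connected cover of $X$ of degree $d$ all of whose new eigenvalues exceed $\frac14+d^{-0.64}$.*

**Corollary 2.** *For every sufficiently large $g$ there is a closed arithmetic hyperbolic surface of genus $g$ with $\lambda_1>\frac14+g^{-0.64}$. Every closed hyperbolic surface with $\lambda_1>\frac14$ is the base of an infinite tower of covers with $\lambda_1>\frac14$.*

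For the first statement, apply Theorem 1 to the Bolza surface, which is arithmetic of genus two and has $\lambda_1>3.8$ [SU]. For the second, iterate Theorem 1.

These surfaces have injectivity radius bounded below, so Theorems 1.1 and 1.2 of [GK] apply to them. We make no claim about congruence covers, uniformly random covers, or surfaces with cusps.

**Method.** We start from a surface with many long boundary geodesics and glue them in pairs. We follow the Green function near energy $\frac14$, with funnels attached to the remaining boundary. Each gluing is a Schur complement, and it creates no small eigenvalue as long as the Green function between the glued circles is small. We choose the pairs at random with a slight bias. The bias cancels the one unstable error caused by working above $\frac14$.

Random gluing along long geodesics appears in [BCP]. Our analysis is inspired by the barrier method [BSS], and by characteristic flows and loop hierarchies in random matrix theory [HL, YY]. I also recall, without having been able to verify it, that sequential pairing with resolvent control was used for regular graphs in a 2026 OpenAI manuscript. No result of these works is used in the proof.

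**Notation.** We write $\|\cdot\|$, $|\cdot|$ and $\|\cdot\|_1$ for the operator, Hilbert–Schmidt and trace norms. The relation $A\lesssim B$, or $A=O_\lesssim(B)$, means $|A|\le n^{o(1)}B$. "Polylog" means $(\log n)^{O(1)}$. Throughout, $\log n\sim\log d$.

## 2. A matching theorem

Let $V$ be a real Euclidean space of dimension $D$, and let $\pi$ be the orthogonal projection onto a subspace $V_0$. A *set of twists* is a finite set $\mathcal R$ of orthogonal maps of $V$, closed under inversion, whose members preserve $V_0$, agree on $V_0$, and average to zero on $V_0^\perp$.

For a finite set $S$ of *sites*, put
$$W_S=\Big\{u\in V^S:\ \pi\sum_a u_a=0\Big\}.$$
An operator $M$ on $V^S$ has blocks $M_{ab}\in\operatorname{End}V$. Elements of $\operatorname{End}V$ act on $V^S$ site by site. For symmetric $E$ with $1+E>0$, define
$$\mathfrak h_E(u)=2\langle u,(1+E)^{-1}u\rangle-\|u\|^2 .$$

**Theorem 3.** *Fix $C_0>1$, let $n=|S|$ be sufficiently large, and suppose $D\le(\log n)^{C_0}$. Let $E$ be a symmetric operator on $V^S$ such that:*

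- (H1) $C_0^{-1}\le 1+E\le C_0$;
- (H2) $\|E_{aa}\|\le n^{-0.64}(\log n)^{C_0}$ *for all $a$;*
- (H3) *the map $B\mapsto n^{-1}\sum_{a,b}E_{ab}BE_{ba}$ has norm at most $1-2n^{-0.32}$ on $(\operatorname{End}V,|\cdot|)$.*

*Then there are disjoint pairs of sites $(i,j)$ and twists $R_{ij}\in\mathcal R$ such that $\mathfrak h_E(u)\ge0$ for every $u\in W_S$ satisfying all the conditions $u_i=R_{ij}u_j$.*

Sections 3 and 4 deduce Theorem 1 from this. Sections 5 and 6 prove Theorem 3.

## 3. The surface to be glued

Put $r=2\,\mathrm{genus}(X)-1$. In Sections 3 and 4, constants may depend on $X$ and the curve $\gamma$ below, but not on $d$.

**Lemma 4.** *For every $A>0$, there is a nonseparating simple closed geodesic $\gamma\subset X$ with the following property. If $\Sigma_0$ is $X$ cut along $\gamma$, then $F=\pi_1\Sigma_0$ has a free basis $x_1,\dots,x_r$ in which the two boundary curves are represented by*
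$$c_L=x_1\cdots x_r,\qquad c_R=x_r\cdots x_1 .$$
*Moreover $\operatorname{dist}(o,go)\ge A|g|-O(1)$ in the universal cover, where $|g|$ is word length.*

*Proof.* Let $\phi$ be pseudo-Anosov and let $\gamma_0$ be nonseparating. The intersection number of $\phi^j\gamma_0$ with any fixed essential simple curve tends to infinity [FM, Ch. 14]. So, given $T$, some $\gamma=\phi^j\gamma_0$ crosses all simple closed geodesics of length at most $T$. Then $\Sigma_0$ has systole at least $T$.

Every point of $\Sigma_0$ is within $\Delta=\operatorname{diam}X$ of its boundary. The orthogeodesics dual to the cut locus of the boundary are disjoint and cut $\Sigma_0$ into discs [BE]. They have length at most $2\Delta$. Keep $r$ of them that cut it into one disc.

In the dual basis, $|g|$ counts the lifts of these arcs crossed by the geodesic from $o$ to $go$. Among any $r+1$ consecutive crossings, two lie on lifts of the same arc, and so are at least $T-2\Delta$ apart.

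Since $r$ is odd, the one-vertex ribbon graph with faces $c_L,c_R^{-1}$ is homeomorphic to $\Sigma_0$. There are finitely many arc systems up to homeomorphism. Hence passing to a basis of this form changes word length by a factor bounded in terms of $r$. Take $T$ large. ∎

Fix $A$ large in terms of $r$. Let $\ell$ be the length of $\gamma$, and put $\tau=5\log d$. Each boundary circle of a cover of $\Sigma_0$ is *left* or *right*. A left and a right circle of the same degree $k$ can be glued in $k$ ways compatible with the projections to $\gamma$. Gluing all circles produces a cover of $X$.

**Lemma 5.** *For all large $d$, there is a surface $\Sigma$, obtained from a degree $d$ cover of $\Sigma_0$ by gluing circles of total degree at most $d^{1/8}$, such that:*

1. *It has $n$ left and $n$ right boundary circles, all of the same degree $k\le(\log d)^{O(1)}$. Each component has at most $d^{1/4}$ of them.*
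2. *No geodesic arc of length at most $\tau$ leaves a boundary circle and returns to it.*
3. *In the universal cover of each component, balls of radius $t$ have area $O(e^{t/10})$.*

*Proof.* Covers of $\Sigma_0$ correspond to Schreier graphs of $F$. Boundary circles correspond to *faces*, the minimal closed paths reading a power of $c_L$ or $c_R$. Each edge lies on one left and one right face.

A *position* is a visit of a face to a vertex. A *shortcut* is a reduced path of at most $w$ edges between two positions, other than a face segment joining them. A *return* is a shortcut from a face to itself. By Lemma 4, we can take $w=\tau/A+O(1)$ so that every essential arc of length at most $\tau$ gives a shortcut between positions within $O(1)$ of its endpoints.

*The tile.* The upper and lower unipotent matrices with off-diagonal entries in $z\mathbb F_2[z]$ generate a free product, by ping-pong. So $F$ embeds in the matrices of $SL_2(\mathbb F_2[z])$ congruent to $1$ modulo $z$, with $g$ having degree at most $C_r|g|$.

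Let $k_0$ be the least power of two exceeding $C_r(2w+6r)$. Let $Q$ be the image of $F$ in
$$SL_2(\mathbb F_2[z]/z^{k_0})\times\mathbb Z/k_0,$$
where the last coordinate is the exponent sum of $x_1$. Then $Q$ is a 2-group, of order at most $d^{1/10}$ because $A$ is large. Its Cayley graph has girth greater than $2w+6r$, and $c_L,c_R$ have order exactly $k_0$.

This graph has no returns. A return would give $c\in\{c_L,c_R\}$ and $g\notin\langle c\rangle$, with $|g|\le w+2r$, whose image is a power of $c$. The commutator $[g,c]$ would contradict the girth bound.

Take a prime $p\asymp\log^5d$ and weight the edges by $(\mathbb Z/p)^2$. The first coordinate indicates the $x_1$-edges. Choose the second so that, for each $s$, the two faces through the edge $(1,x_s)$ have different total weights. These faces have different edge sets, so a random choice succeeds with probability at least $1-r/p$. Their weights are then linearly independent.

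The resulting $(\mathbb Z/p)^2$-cover is our *tile*. It has $N=|Q|p^2$ vertices and no returns, and all its faces have degree $k=k_0p$. Fix a lift $e_s$ of $(1,x_s)$. The two faces through $e_s$ have at most $(rk_0)^2$ pairs of positions within distance $w$. Indeed, two such pairs with the same projection differ by a deck transformation preserving both faces, which must be trivial.

*A gadget to adjust the degree.* Start with the Schreier graph $\mathbb Z/r$, on which every generator adds one. Call its vertices *central*. For each $x_s$-edge $y\to y+1$, take a fresh tile with $e_s=(a\to b)$. Replace these two edges by $y\to b$ and $a\to y+1$.

The resulting *gadget* has $r+r^2N$ vertices. It has $r$ left and $r$ right *exceptional* faces, of degree $rk+1$, each visiting each central vertex once. Its other faces are unchanged.

The gadget has no returns. By the girth bound, a reduced path of length at most $w$ visits central vertices at most once. Suppose its ends are positions on one face. If it avoids the central vertices, it lies in a tile and is a face segment. If it visits $y$, the face is exceptional. The tile property then shows that both halves are face segments starting at the unique position at $y$.

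Call a point of an exceptional circle *exposed* if an essential arc of length at most $\tau$ joins it to an exceptional circle. The bound on close pairs shows that the exposed points lie in $O(k_0^2)$ unit intervals. Here we use that a path leaving a tile passes an endpoint of $e_s$, which lies on both faces through $e_s$.

*Assembly.* Since $\gcd(r,N)=1$, we can choose $J\in[N,2N)$ with $Jr\equiv d\pmod N$. Take $J$ gadgets and enough tiles to make the total degree $d$. For $1\le s\le r$, glue the $s$-th right exceptional circle of gadget $i$ to the $s$-th left exceptional circle of gadget $i+s\pmod J$. Choose these gluings so that no point is exposed from both sides. This excludes only $O(k_0^4)$ of the $rk+1$ choices. Property 1 follows.

A geodesic of length at most $\tau$ now crosses at most two glued circles. The adjacency graph of the gadgets is simple, so an arc violating property 2 would contain a return. This proves property 2.

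In the universal cover of $\Sigma_0$, a set of diameter $2t$ has area $O(e^{t/50})$ and meets $O(e^{t/50})$ boundary lines, because $A$ is large. Thus for $t\le\tau$ the balls in property 3 have area $O(e^{3t/50})$. Covering larger balls iteratively by balls of radius $\tau$ proves property 3. ∎

## 4. Proof of Theorem 1

### The boundary operator

Attach funnels to $\Sigma$, and let $\frac12<s\le\frac34$. By Lemma 5(3), the critical exponent is at most $1/10$. Hence the spectrum of the completed surface starts at $\frac14$ [Su]. Its resolvent kernel $G_s$ at energy $s(1-s)$ is the Poincaré sum of the resolvent kernel of $\mathbb H$. Uniformly in $s$, the latter is $O(1+|\log t|)$ at distance $t\le1$ and $O(e^{-t/2})$ at distance $t\ge1$.

On a funnel, the minimum of $\int|\nabla f|^2-s(1-s)f^2$ with prescribed boundary values is $\langle\Lambda_sf,f\rangle$, where $\Lambda_s$ is the Fourier multiplier
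$$\Lambda_s(\xi)=2\,\frac{|\Gamma((s+1+i\xi)/2)|^2}{|\Gamma((s+i\xi)/2)|^2}.$$
This follows by differentiating at $t=0$ the decaying radial solution
$$(\cosh t)^{-s}\,{}_2F_1\big(\tfrac{s+i\xi}2,\tfrac{s-i\xi}2;s+\tfrac12;\cosh^{-2}t\big).$$
The variational description and Stirling's formula give $\Lambda_s\asymp1+|\xi|$ and $0\le\partial_s\log\Lambda_s\le C$.

For $f\in H^1(\Sigma)$, put $\mathcal Tf=\Lambda_s^{1/2}f|_{\partial\Sigma}$ and
$$q_s(f)=\int_\Sigma\big(|\nabla f|^2-s(1-s)f^2\big)+\|\mathcal Tf\|^2 .$$
By Schur's test and Lemma 5(3), the resolvent compressed to $L^2(\Sigma)$ has bounded norm. This says $\|f\|_{L^2}^2\le Cq_s(f)$. Therefore
$$\|f\|_{H^1}^2+\|\mathcal Tf\|^2\le Cq_s(f).\tag{1}$$
Taking adjoints with respect to $q_s$, define an operator $\mathsf E$ on $L^2(\partial\Sigma)$ by
$$1+\mathsf E=2\mathcal T\mathcal T^*=2\Lambda_s^{1/2}\,G_s|_{\partial\Sigma\times\partial\Sigma}\,\Lambda_s^{1/2}.$$
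The boundary has a collar of fixed width, so $\mathcal T$ has a uniformly bounded right inverse. Consequently
$$c\le1+\mathsf E\le C,\qquad q_s(f)\ge2\langle\mathcal Tf,(1+\mathsf E)^{-1}\mathcal Tf\rangle.\tag{2}$$

In the Poincaré sum, the lifts on a single boundary line give the kernel of a hyperbolic cylinder. Its boundary multiplier is $(2\Lambda_s)^{-1}$. Thus $\mathsf E$ comes exactly from the remaining lifts.

From a circle to itself, this remaining kernel is $O(e^{-0.4\tau})=O(d^{-2})$, by Lemma 5. Between arbitrary circles, it is bounded and solves the eigenvalue equation in each variable on a two-sided collar of fixed width. Interior analyticity bounds its Fourier coefficients by $Cke^{-c\max(|\xi|,|\xi'|)}$. So restricting $\mathsf E$ to frequencies $|\xi|\le\log^2d$ changes it by at most $d^{-2}$ in norm. Call this restriction $\mathsf E_{\rm low}$.

Group the circles into $n$ sites, each consisting of a left and a right circle in different components. Let $V$ be the space of pairs of real functions on $\mathbb R/k\ell\mathbb Z$ with frequencies at most $\log^2d$. Let $V_0$ consist of the $\ell$-periodic pairs. A twist exchanges the two functions and translates each by an arbitrary multiple of $\ell$. It describes gluing the left circle of each of two sites to the right circle of the other. This is a set of twists, $\dim V$ is polylog, and $\|(\mathsf E_{\rm low})_{aa}\|\lesssim d^{-2}$.

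### Verification of (H3)

Fix
$$s=\tfrac12+n^{-0.32}\log^5d,\qquad s_1=s-1/d,\qquad \Theta=d(1-\Lambda_{s_1}/\Lambda_s).$$
Then $0\le\Theta\le C$. For a unit vector $v\in V$ placed at one site, put $l(f)=\langle v,\mathcal Tf\rangle$. The diagonal estimate at $s$ and at $s_1$ gives
$$\sup(2l-q_s)=\tfrac12+O_\lesssim(d^{-2}),\qquad
\sup(2l-q_{s_1})=\tfrac12+\frac{\langle v,\Theta v\rangle}{2d}+O_\lesssim(d^{-2}).$$
The first supremum is attained at $f_v=\mathcal T^*v$, and $\mathcal Tf_v=\frac12(1+\mathsf E)v$. Also
$$d(q_s-q_{s_1})(f)=(s+s_1-1)\|f\|_{L^2}^2+\langle\mathcal Tf,\Theta\mathcal Tf\rangle.$$
Testing the second supremum with $f_v$ therefore gives
$$\langle v,\Theta v\rangle\ge\langle\mathsf Ev,\Theta\mathsf Ev\rangle+4(s+s_1-1)\|f_v\|_{L^2}^2-O_\lesssim(d^{-1}).$$

Since $l(f_v)\ge c$, we have $\|f_v\|_{L^2(\partial\Sigma)}\ge c/\log d$. The trace inequality $\|f\|^2_{L^2(\partial\Sigma)}\le C\|f\|_{L^2}\|f\|_{H^1}$ and (1) then give $\|f_v\|_{L^2}^2\ge c/\log^4d$.

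Hence $\Theta$ is positive definite on $V$, and the map in (H3), formed with $\mathsf E_{\rm low}$, sends $\Theta$ to at most $(1-3n^{-0.32})\Theta$. This map is completely positive, so its spectral radius is at most $1-3n^{-0.32}$. It is self-adjoint, so its norm has the same bound.

### Gluing

Put $\lambda_*=\frac14+2n^{-0.64}$ and $E=\mathsf E_{\rm low}+C'(\lambda_*-s(1-s))$, where $C'$ is a large constant. Then $E$ satisfies (H1)–(H3). By (1) and (2),
$$\int_\Sigma\big(|\nabla f|^2-\lambda_*f^2\big)\ge\mathfrak h_E\big((\mathcal Tf)_{\rm low}\big),\tag{3}$$
since the high frequencies contribute a nonnegative term. Glue as prescribed by Theorem 3, and glue any remaining circles arbitrarily. We obtain a degree $d$ cover $Y\to X$.

Suppose $f$ is a normalized new eigenfunction with eigenvalue $\lambda\le\frac14+d^{-0.64}$. Let $f_0$ be the function on $\gamma$ obtained by summing $f$ over the $nk$ sheets on the newly glued circles. It equals minus the sum over the sheets glued in Lemma 5. Hence $\|f_0\|^2_{L^2(\gamma)}=O(d^{1/8})$.

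Extend $-(f_0)_{\rm low}/(nk)$ to a collar in $X$, and pull it back to a function $g$ on $Y$. Then $\|g\|_{H^1}^2\lesssim d^{-7/8}$. The vector $(\mathcal T(f+g))_{\rm low}$ lies in $W_S$ and satisfies the gluing conditions. New functions and pullbacks are orthogonal for both terms on the left of (3), so
$$0\le\lambda-\lambda_*+d^{-7/8+o(1)}.$$
This is false for large $d$. In particular $0$ is not a new eigenvalue, so $Y$ is connected. ∎

## 5. The pairing process

We now prove Theorem 3. Write $\Pi$ for the projection onto $W_S$, and put
$$e_a=E_{aa},\qquad w_{ab}=\|E_{ab}\|,\qquad r_a=\sum_b|E_{ab}|^2 .$$

First replace $E$ by $\Pi E\Pi$. This decreases $\mathfrak h_E$ on $W_S$ and preserves (H1). The change has rank at most $2D$, bounded norm, and blocks $O(n^{-1/2})$. So now $\|e_a\|\lesssim n^{-1/2}$, $|\sum_ae_a|\lesssim n^{0.36}$, and the norm in (H3) is at most $1-n^{-0.32}$. Testing (H1) on two sites gives a constant $\alpha<1$ with $w_{ab}\le\alpha^3$. Call this initial matrix $E_0$.

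### 5.1 One step

Suppose $m$ sites remain, $E=\Pi E\Pi$, and $1+E>0$. Choose $P=\{i,j\}$ and a twist $R$. Put $S'=S\setminus P$, and let $\Pi'$ project onto $W_{S'}\subset W_S$. Define
$$J=\begin{pmatrix}0&R\\R^T&0\end{pmatrix},\qquad G=(J\Pi_{PP}-E_{PP})^{-1},$$
$$E^\sharp=E+E_{\cdot P}GE_{P\cdot},\qquad E'=\Pi'E^\sharp\Pi'.$$

**Lemma 6.** *Suppose $m>4$ and $\|E_{PP}\|\le\frac12$. Then $1+E'>0$. If $u\in W_S$ and $u_i=Ru_j$, then $\mathfrak h_E(u)\ge\mathfrak h_{E'}(\Pi'u)$, and $\Pi'u$ satisfies the same gluing conditions on $S'$ as $u$.*

*Proof.* The matrix $\Pi_{PP}$ commutes with $J$. The isometry $\iota=\Pi_{\cdot P}\Pi_{PP}^{-1/2}$ identifies $V^P$ with $Z=W_S\ominus W_{S'}$. Under this identification, $\|E_{ZZ}\|<1$, the gluing condition reads $Ju_Z=u_Z$, and $E^\sharp=E+E_{\cdot Z}(J-E_{ZZ})^{-1}E_{Z\cdot}$. Cauchy–Schwarz gives
$$2\langle u,(1+E)^{-1}u\rangle>\|u_Z\|^2\qquad(u\ne0).\tag{4}$$

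Given $p'\in W_{S'}$, put $p_Z=(J-E_{ZZ})^{-1}(Ep')_Z$, $p=p'+p_Z$, and $u=(1+E)p$. Then $Ep=E'p'+Jp_Z$. Hence
$$u_Z=(1+J)p_Z,\qquad\Pi'u=(1+E')p',\qquad \mathfrak h_E(u)=\|p'\|^2-\|E'p'\|^2.$$
By (4), $2\langle p',(1+E')p'\rangle=\mathfrak h_E(u)+\|\Pi'u\|^2>0$ for $p'\neq0$. Thus $1+E'>0$ and $\mathfrak h_E(u)=\mathfrak h_{E'}(\Pi'u)$.

If $z\in Z$ and $Jz=z$, then $\mathfrak h_E(u,z)=\langle(1-J)p_Z,z\rangle=0$, while $\mathfrak h_E(z)\ge0$ by (4). So $u$ minimizes $\mathfrak h_E$ among glued vectors with the same projection. Finally, on $S'$ the projection adds to a glued vector the constant $\pi(u_i+u_j)/(m-2)$, which every twist fixes. ∎

Adding a positive semidefinite matrix to $E'$ only decreases $\mathfrak h_{E'}$. It therefore suffices to reach $\|E\|<1$ by such steps and additions, for then $\mathfrak h_E\ge0$.

Write $\omega=\|E_{PP}\|$. The resolvent identity gives
$$\|(G-J)_{i\cdot}\|=O(\|e_j\|+w_{ij}+1/m),\qquad G=J+JE_{PP}J+O(\omega^2+1/m),\tag{5}$$
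and symmetrically for row $j$. Also, for $a\in S'$,
$$(\Pi'E^\sharp)_{a\cdot}=E^\sharp_{a\cdot}+\frac{\pi(E^\sharp_{i\cdot}+E^\sharp_{j\cdot})}{m-2}.\tag{6}$$

### 5.2 Observables and their reference values

Let $\mathfrak B=\operatorname{End}V_0\oplus\operatorname{End}V_0^\perp$. Let $\langle M\rangle$ be the orthogonal projection of $m^{-1}\sum_aM_{aa}$ onto $\mathfrak B$. The map $\mathcal AB=\operatorname{avg}_RRBR^T$ is a self-adjoint contraction that preserves positivity, has range in $\mathfrak B$, and vanishes on $\mathfrak B^\perp$. For arguments in $\mathfrak B$, define
$$x=\langle E\rangle,\qquad LB=\langle EBE\rangle,\qquad T_p(B_1,\dots,B_p)=\operatorname{tr}(EB_1\cdots EB_p).$$
Let $L_0$ and $T_3^0$ be the initial values. With $\rho=m/n$ and $h=2/m$, set
$$U=\rho\big(1-(1-\rho)\mathcal AL_0\big)^{-1},\qquad \bar L=L_0U,\qquad\bar T=T_3^0(U\cdot,U\cdot,U\cdot).$$
The Neumann series shows that $U$ and $\bar L$ preserve positivity, that $\bar L$ is self-adjoint, and that
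$$\|U\|\le1,\qquad\|\bar L\|\le\frac m{m+n^{0.68}}.$$
A prime denotes the value after one step. Differentiating in $\rho$ gives
$$U'=U\big(1+h(\mathcal A\bar L-1)\big)+O(m^{-2}).\tag{7}$$

Let $m_1,\dots,m_5$ be $n^{0.76},n^{0.7},n^{0.675},n^{0.3},n^{0.25}$, rounded to the parity of $n$. Define weights backwards, starting from $Q=1$ at $m_5$, by
$$Q=(1-h)Q'+h(\mathcal A\bar LQ'+1).$$
Then $1\le Q\le\sqrt D(1+\log n)$. Whenever $\|L-\bar L\|\le n^{-0.001}$, we have
$$0\le Q'+h(\mathcal AL-1)Q'\le Q.\tag{8}$$
Put $\Gamma=\exp\sqrt{\log n}$ and $\varphi(z)=\exp\sqrt{1+z/\Gamma}$, and define
$$z_a=\operatorname{tr}(EQE)_{aa},\qquad\Phi=\frac1m\sum_a\varphi(z_a),\qquad v=\sum_a\operatorname{tr}(Qe_a^2).$$

For $a\neq b$, define $f_{ab}=w_{ab}/\alpha^2$ initially, and update by
$$f'_{ab}=\max(f_{ab},f_{ai}f_{jb},f_{aj}f_{ib}).$$
Initially $f_{ab}\le\alpha$, and $\sum_bf_{ab}^q\le1$ for some $q=O(\log\log n)$. Both inequalities are preserved by the update.

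### 5.3 The random choice

Let $K=n^\varepsilon$ and $\zeta=1/K$. Write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le K^CB$ with $C$ absolute. We fix $\varepsilon>0$ so small that all these factors $K^C$ are below $n^{10^{-5}}$. The symbol $n^{-c}$ denotes some fixed negative power of $n$.

Join two sites if $w_{ab}>\zeta$. A pair $(i,j)$ is *allowed* if its distance in this graph exceeds three. Choose $(i,j,R)$ with probability proportional to
$$\mathbf 1_{\rm allowed}\,\big(1-\sin(\beta\psi)\big),\qquad\psi=\operatorname{tr}(R^TE_{ij}).$$
Here $\beta=\xi m^2/n$, with $\xi=n^{-0.399}$, in the *control window* $m_2<m\le m_1$. Outside it, $\beta=0$.

In the control window we also add to $E'$ the positive semidefinite *correction*
$$n^{0.003}m^{-1}\,\Pi'x_-\Pi',$$
where $x=x_+-x_-$ is the decomposition into positive and negative parts.

We stop at $m_5$, or at the first state violating one of the following conditions.

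- **(A)** $\|e_a\|\le\zeta D\log^3n$, and $w_{ab}\le\alpha\max(f_{ab},\sqrt\zeta)$ for $a\ne b$.
- **(B)** $\Phi\le\log^3n$.
- **(C)** $v\le K$.
- **(D)** For $m\ge m_3$: $\ m|L-\bar L|\le n^{0.672}$, $\ |T_3-\bar T|\le n^{0.998}$, and $T_4(Q,Q,Q,Q)\le Kn^2/m$.
- **(E)** For $m\ge m_3$: $\ |x|\le n^{-0.01}m^{-1/2}$. For $m_2\le m\le m_1$: $\ |x|\le n^{-0.3995}$.
- **(F)** For $m\le m_3$: $\ \operatorname{tr}E^2\le mn^{-0.002}$.

They hold initially. We show that, with probability $1-o(1)$, each holds at every visited state, including the last, and that $\operatorname{tr}E^2<1$ at $m_5$. This proves Theorem 3. From now on, $\mathbb E$ and $\mathbb P$ refer to one step from a state satisfying (A)–(F), and "rms" means root mean square.

### 5.4 Basic estimates

Let $\kappa=n^{1/2}m^{-3/4}$ for $m>m_3$, and $\kappa=n^{-0.001}$ otherwise. Put
$$\theta=\kappa\sqrt m,\qquad\nu=n/m,\qquad\sigma=(1+\beta)/\sqrt m,\qquad\eta=m^{-1/2}+\beta\theta/m.$$
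We always have $\beta\le\theta$, $\sigma\le n^{-0.12}$, $\beta\kappa^2=O(n^{-0.019})$ and $\eta\theta=O(n^{-0.001})$. For $m>m_3$,
$$\nu=\kappa\theta,\qquad \kappa\le\eta\theta=O(n^{-0.006}),\qquad\eta n=O(n^{0.671}).\tag{9}$$
The stopping conditions imply (8) and
$$\|L\|\le1,\quad\operatorname{tr}E^2\le Dm,\quad\|E\|\prec\theta,\quad r_a\le z_a\le4\Gamma\log^2n\lesssim1.$$
They also imply that the correction has norm at most $m^{-3/2}$, and that each site has $O_\prec(1)$ forbidden partners. On allowed pairs $\omega\lesssim\zeta$, so Lemma 6 applies.

Let $1+\chi$ be the density of our choice relative to the uniform measure on $S^2\times\mathcal R$. The uniform mean of $\psi$ is zero, and $\sum_j\psi^2\lesssim1$. So the normalizing constant is $1+O_\prec(\sigma^2)$, the density is at most $3$, and
$$\chi=-\beta\psi+\chi_1,\qquad\operatorname{avg}_j|\chi_1|\prec\sigma^2,\qquad\operatorname{avg}_j\chi^2\prec\sigma^2.\tag{10}$$
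These bounds hold for each fixed $i,R$, and symmetrically in $i,j$. By (C), $\mathbb E\omega^2\lesssim K/m$.

For every matrix $M=\Pi M\Pi$ determined by the current state,
$$|\mathbb E\operatorname{tr}(JM_{PP})|+|\mathbb E\operatorname{tr}(GM_{PP})|\prec\eta\|M\|_1/m.\tag{11}$$
To see this, note that the uniform mean of $\operatorname{tr}(JM_{PP})$ vanishes, because $\operatorname{avg}R$ is supported on $V_0$. For fixed $R$, Schur's test and (10) bound the operator norm of the scalar kernel $\chi(i,j,R)$ by $O_\prec((1+\beta)\theta)$. This handles $J$. For $G-J$, use (5). The coefficient of $M_{ii}$ has mean $O_\prec(m^{-1/2})$ over $j$, and Cauchy–Schwarz handles the off-diagonal blocks. The total is $O_\prec(m^{-3/2}\|M\|_1)$.

We use the following consequence of the maximal inequality for nonnegative supermartingales. Suppose $Z\ge0$ and
$$\mathbb EZ'\le\Big(1+\frac C{m\log n}\Big)Z+s_m$$
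on a range starting at $m_0$, with deterministic $s_m\ge0$. A union bound over dyadic scales shows that, with probability $1-o(1)$, all visited states in this range satisfy
$$Z_m\le\log^2n\,\Big(Z_{m_0}+\sum_{m/2<l\le m_0}s_l\Big).\tag{12}$$
Now let $Z$ be vector-valued, with $|\mathbb EZ'|\le|Z|+a_m$ and $\mathbb E|Z'-Z|^2\le b_m^2$. Applying (12) to $|Z|^2$ gives
$$|Z_m|^2\lesssim|Z_{m_0}|^2+\sum_{m/2<l\le m_0}(la_l^2+b_l^2).\tag{13}$$
Both sums are restricted to the range in question.

## 6. The process does not stop early

### 6.1 Entries: condition (A)

Put $w_a=w_{ai}+w_{aj}$. For surviving sites, (6) gives
$$\delta_{ab}:=E'_{ab}-E_{ab}=E_{aP}GE_{Pb}+O\big((w_a+w_b)/m+m^{-3/2}\big).\tag{14}$$
Set $\delta_{ab}=0$ if $a$ or $b$ is removed. By (5),
$$\mathbb E\|E_{aP}(G-J)\|^2\prec m^{-2}.\tag{15}$$
Hence $\mathbb E\|\delta_{ab}\|^2\prec m^{-2}$. Also $\|\mathbb E\delta_{ab}\|\prec\eta/m$ by (11), since the steps removing $a$ or $b$ contribute $O_\prec(m^{-3/2})$.

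Call an increment *large* if its norm exceeds $\zeta$. This has probability $O_\prec(m^{-2})$. Summing over sites and times shows that, with probability $1-o(1)$:

- no diagonal block has two large increments, since the expected number of such occurrences is $O_\prec(1/m_5)$;
- no block has twenty large increments, since the corresponding bound is $O_\prec(n^2m_5^{-20})$.

The small increments have total drift $O_\prec(n^{-0.12})$ and total conditional variance $O_\prec(1/m_5)$. Freedman's inequality [Fr] bounds the probability that a martingale ever deviates by $t$ by $2\exp(-t^2/(2s^2+2bt))$, where $b$ bounds its increments and $s^2$ its total conditional variance. Applied to each scalar entry, it shows that all partial sums of small increments have norm at most $\zeta D\log^2n$, with probability $1-o(1)$.

For an allowed step, $\min(w_{ai},w_{aj})\le\zeta$ and $\max(w_{ai},w_{aj})\le\alpha^2$. By (5) and (14), every diagonal increment therefore has norm at most $\alpha\zeta D\log^3n$. Since at most one is large, the diagonal bound in (A) persists.

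For $a\ne b$,
$$\|\delta_{ab}\|\le\max(w_{ai}w_{jb},w_{aj}w_{ib})+O_\lesssim(\zeta).$$
If $w_{ab}>\zeta$, this is $O_\lesssim(\zeta)$, because the step is allowed. If $w_{ab}\le\zeta$, the new value is at most $\alpha^2\max(f'_{ab},\sqrt\zeta)+O_\lesssim(\zeta)$. Starting from the last large increment of the second kind, or from the initial state, we obtain
$$w_{ab}\le\alpha^2\max(f_{ab},\sqrt\zeta)+O_\lesssim(\zeta)$$
at all times. This proves (A).

### 6.2 Rows: condition (B)

Fix $a$. If $a\notin P$, then by (6) its new row, before correction, is $(E_{a\cdot}+cE_{P\cdot})\Pi'$, where $c=E_{aP}G+O(1/m)$. The projection $\Pi'$ commutes with $Q'$ and vanishes on $V^P$. Therefore
$$z_a'\le|(E_{a\cdot}+cE_{P\cdot})Q'^{1/2}|^2-|(E_{aP}+cE_{PP})Q'^{1/2}|^2+O_\lesssim(m^{-3/2}).\tag{16}$$
Put $M=EQ'E$. Write the right side as $z_a+\Delta=\operatorname{tr}M_{aa}+H+\Xi$, where
$$H=\operatorname{tr}E_{ai}(RM_{jj}R^T-Q')E_{ia}+\operatorname{tr}E_{aj}(R^TM_{ii}R-Q')E_{ja}.$$
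Set $\Delta=H=\Xi=0$ when $a\in P$. This convention changes the means below by at most $n^{-c}/m$.

Let $y=\|c-E_{aP}J\|+\|cE_{PP}\|$. As in (15), $\mathbb Ey^2\prec m^{-2}$. Expanding (16),
$$\Xi=2\operatorname{tr}(E_{aP}JM_{Pa})+O_\lesssim\big(y\|M_{Pa}\|+w_{ai}w_{aj}\|M_{ij}\|+y(w_a+y)+m^{-3/2}\big).$$
Both $M_{Pa}$ and $M_{ij}$ have rms $O_\prec(\kappa)$. So (11) and Cauchy–Schwarz give $|\mathbb E\Xi|+\mathbb E\Xi^2\le n^{-c}/m$.

The uniform mean of $H$ is $h\operatorname{tr}\big(E[(\mathcal AL-1)Q']E\big)_{aa}$. By (8) and (10), it follows that $\mathbb E\Delta\le n^{-c}/m$. Since $\operatorname{avg}_jz_j$ is at most polylog, we also have $\mathbb E|H|\le\Lambda\Gamma/m$ for a polylog quantity $\Lambda$.

Call the step *bad* if $|H|>\Gamma/(\Lambda\log n)$ or $|\Xi|>1$. Up to exchanging $i,j$, the first event requires $w_{ai}\ge1/\text{polylog}$ and $z_j\ge\Gamma/\text{polylog}$. By (A) and $\sum_bf_{ab}^q\le1$, the number of such $i$ is at most
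$$\exp O((\log\log n)^2)=\Gamma^{o(1)}.$$
Markov's inequality in $j$ now gives $\mathbb P(\mathrm{bad})\le\Gamma^{-1+o(1)}/m$.

On other steps, concavity of the square root gives $\varphi(z_a')\le\varphi(z_a)(1+t\Delta+t^2\Delta^2)$, where $0<t\le1/\Gamma$ depends only on $z_a$. The negative part of $H$ is at most polylog. The preceding bounds therefore give
$$\mathbb E\big[(t\Delta+t^2\Delta^2)\mathbf 1_{\text{not bad}}\big]\le \frac C{m\log n}.$$

On bad steps, use the triangle inequality in (16):
$$\sqrt{z_a'}\le\sqrt{z_a}+w_{ai}\sqrt{z_j}+w_{aj}\sqrt{z_i}+1.$$
Thus $\varphi(z_a')/\varphi(z_a)\le2\varphi(z_j)^{w_{ai}}\varphi(z_i)^{w_{aj}}$. By (B), all values $\varphi(z_b)$ are at most $n^2$. So this ratio is bounded unless, say, $w_{ai}>1/\log n$. In that case $w_{aj}\le\zeta$, there are $\Gamma^{o(1)}$ choices of $i$, and the ratio is $O(\varphi(z_j)^\alpha)$. By Hölder's inequality, its contribution is at most
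$$C\,\mathbb P(\mathrm{bad})^{1-\alpha}\big(\Gamma^{o(1)}\Phi/m\big)^\alpha\le\Gamma^{-(1-\alpha)+o(1)}/m.$$

Finally, $\mathbb P(a\in P)=h(1+O_\prec(\sigma))$. Summing over $a$ gives $\mathbb E\Phi'\le(1+C/(m\log n))\Phi$. Since initially $\Phi\le3$, (12) proves (B).

### 6.3 Diagonal blocks: condition (C)

By (5) and (14), $\delta_{aa}=I_a+N_a+O_a$, where
$$I_a=E_{aP}JE_{Pa},\qquad N_a=E_{ai}Re_jR^TE_{ia}+E_{aj}R^Te_iRE_{ja},$$
$$\|O_a\|\lesssim w_{ai}w_{aj}w_{ij}+w_a^2\omega^2+w_a/m+m^{-3/2}.$$
Expand $v'=\sum_{a\notin P}\operatorname{tr}Q'(e_a+\delta_{aa})^2$.

*Quadratic terms.* If $\|B\|\le\alpha$ and $e$ is symmetric, then $(BeB^T)^2\le\alpha^2Be^2B^T$. One of the two summands of $N_a$ is $O(w_{ai}w_{aj})$. Use the factor $\alpha^2$ to absorb cross terms. Since $\sum_a\mathbb E(w_{ai}w_{aj}+\|O_a\|)^2\lesssim1/m$, we obtain from (10)
$$\mathbb E\sum_{a\notin P}\operatorname{tr}Q'\delta_{aa}^2\le h\sum_b\operatorname{tr}\big((\mathcal ALQ')e_b^2\big)+O_\lesssim(1/m).$$
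Adding $\mathbb E\sum_{a\notin P}\operatorname{tr}Q'e_a^2$ gives at most $v+O_\lesssim(1/m)$, by (8).

*Linear terms.* We may include $a\in P$, at a cost $O_\lesssim(\mathbb E\omega^3)=O_\lesssim(1/m)$. Let $g_i=\sum_a\|e_a\|w_{ai}^2$. Then $g_i\lesssim\zeta$ and $\operatorname{avg}_ig_i^2\lesssim K/m$. The $O_a$ terms contribute
$$\lesssim\mathbb E(g_i+g_j)(w_{ij}+\omega^2)+\sqrt K/m\lesssim\sqrt K/m.$$

The uniform mean of $N_a$ is $h(E(\mathcal Ax)E)_{aa}$. So the $N_a$ terms contribute
$$\prec\big(|x|\sqrt{\operatorname{tr}E^2}+\sigma\big)/m,$$
which is at most $n^{-c}/m$. For $m>m_3$ this follows from (E). Otherwise use (F) and $|x|\le\sqrt{K/m}$.

The uniform mean of $I_a$ is zero. By Schur's test, $\chi_1$ contributes $O_\prec((1+\beta^2)/m^2)$ to $\mathbb EI_a$. The term $-\beta\psi$ contributes $\beta/m^2$ times an average of sums of $O(D^2)$ blocks $(EBEB'E)_{aa}$, with $B,B'$ bounded. Such a block has mean square over $a$ at most $n^{o(1)}\operatorname{tr}E^4/m\prec\nu^2$. Hence the $I_a$ terms contribute $O_\prec((\beta\nu+1+\beta^2)m^{-3/2})$, which is at most $n^{-c}/m$.

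Altogether $\mathbb Ev'\le v+O_\lesssim(\sqrt K/m)$. Initially $v\lesssim1$, so (12) gives $v\lesssim\sqrt K$. This proves (C).

### 6.4 Moments: condition (D)

Here $m>m_3$. By (D), $\operatorname{tr}E^4\le K\theta^4=Km\nu^2$, $\|E^3\|_1\prec n$, and $|T_3|\lesssim n$. Put
$$\mathcal DT_p(B_1,\dots,B_p)=\sum_lT_p(B_1,\dots,(\mathcal AL-1)B_l,\dots,B_p).$$

**Lemma 7.** *For arguments in $\mathfrak B$ of norm $O_\lesssim(1)$,*
$$\begin{aligned}
\mathbb ET_2'&=(1-2h)T_2+2\operatorname{tr}\big((\mathcal ALB_1)(LB_2)\big)+O_\prec(n^{0.671}/m),\\
\mathbb ET_3'&=T_3+h\mathcal DT_3+O_\prec(n^{-0.006}\nu),\\
\mathbb ET_4'&=T_4+h\mathcal DT_4+O_\lesssim(\sqrt K\nu^2).
\end{aligned}$$
*The increments of $T_2$ and $T_3$ have rms $O_\prec(\nu)$ and $O_\prec(\nu^2)$, respectively.*

*Proof.* The correction changes $T_2,T_3$ by $O_\prec(m^{-1/2})$ and $T_4$ by $O_\prec(\nu m^{-1/2})$, so we may ignore it. Since $\Pi'=\Pi-\iota\iota^*$ and $B_l\iota=\iota B_l$,
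$$T_p'=\operatorname{tr}\prod_{l=1}^p(E+EGE)(B_l-\Pi_{PP}^{-1}B_l),$$
where $G$ and $\Pi_{PP}^{-1}$ are extended by zero outside $V^P$.

Expand the product. A term of type $(g,b)$ has $g$ insertions of $G$ and $b$ insertions of $-\Pi_{PP}^{-1}B_l$. These separate $g+b$ blocks $M_{PP}$, where each $M$ is a *chain* $EB\cdots BE$. The *length* of a chain is its number of factors $E$, and the lengths sum to $p+g$.

For a chain of length one, $M_{PP}$ has norm $O_\lesssim(\zeta)$ and rms $O_\prec(m^{-1/2})$. The same bounds hold for $G-J$ and $\Pi_{PP}^{-1}-1$. For length $s\ge2$, the row bounds and Hölder's inequality give
$$\|M_{PP}\|\prec\theta^{s-2},\qquad\operatorname{rms}\|M_{ij}\|\prec\theta^s/m.$$
Splitting a chain into pieces of length at most two gives the further bounds
$$\|M_{PP}\|\lesssim1\ \ (s=2),\qquad\mathbb E\|M_{PP}\|^2\lesssim K\nu^2\ \ (s=3),\qquad\mathbb E\|M_{PP}\|\lesssim K\nu^2\ \ (s=4).$$

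*Type $(1,0)$.* By (11), the means for $p=2,3,4$ are $O_\prec(\eta\nu)$, $O_\prec(\eta\nu^2)$ and $O_\prec(\eta\theta\nu^2)$. These are acceptable by (9). In all other terms, every chain has length at most $p$.

*Main terms.* In types $(0,1)$ and $(2,0)$, replace $G$ by $J$ and $\Pi_{PP}^{-1}$ by $1$, and keep only the diagonal blocks of the chains. By (10), using the uniform measure costs $O_\prec(\sigma\nu^{p-2})$.

Type $(0,1)$ then gives $-phT_p$. Each term of type $(2,0)$ gives $2\operatorname{tr}((\mathcal A\langle M\rangle)\langle M'\rangle)$. For $p=2$ this is the stated term. For $p\ge3$ and $M=EB_lE$, it equals $hT_p(\dots,\mathcal ALB_l,\dots)$. For $p=4$ there are also terms with lengths $(3,3)$. They are $O_\lesssim(\nu^2)$ because $|T_3|\lesssim n$.

*Remaining terms, $p\le3$.* Each contains $G-J$, $\Pi_{PP}^{-1}-1$, a chain of length one, or an off-diagonal block. Indeed, having no chain of length one forces $g+2b\le p$, and an odd number of factors $J$ forces an off-diagonal block. At most one chain has length three. The means are therefore $O_\prec(\kappa^2)$ for $p=2$ and $O_\prec(\kappa\nu)$ for $p=3$.

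*Remaining terms, $p=4$.* A term with no chain of length four and at most one of length three has mean $O_\lesssim(\sqrt K\nu)$. Otherwise its lengths are $(3,3)$, or one length is four and the others are at most two. If it contains a factor of norm $O_\lesssim(\zeta)$, its mean is $O_\lesssim(\zeta K\nu^2)=O_\lesssim(\nu^2)$. If not, it has type $(2,0)$ with two off-diagonal blocks, and its mean is $O_\prec(\kappa^2\nu^2)$.

Finally, for $p\le3$, type $(1,0)$ has rms $O_\prec(\theta^{p+1}/m+\theta^{p-1}m^{-1/2})$, and all other terms have rms $O_\prec(\nu^{p-2})$. ∎

Let $Z=m(L-\bar L)$. Lemma 7 and (7) give
$$\mathbb EZ'=(1-2h)Z+h(\bar L\mathcal AZ+Z\mathcal AL)+O_\prec(n^{0.671}/m).$$
The displayed linear map of $Z$ is a contraction. So (13) gives $|Z|\prec n^{0.671}+n/\sqrt m\prec n^{0.671}$.

Next let $Z=T_3-\bar T$. Since $|L-\bar L|=O(n^{-0.003})$,
$$\mathbb EZ'=(1+h\mathcal D)Z+O_\prec(n^{-0.003}\nu).$$
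Again the linear map is a contraction, and (13) gives $|Z|\prec n^{0.997}+n\kappa^2\prec n^{0.997}$.

Finally let $Z=T_4(Q,Q,Q,Q)$. The function $B\mapsto\operatorname{tr}(EB)^4$ is increasing on positive semidefinite matrices. So Lemma 7 and (8) give $\mathbb EZ'\le Z+O_\lesssim(\sqrt K\nu^2)$. By (12), $Z\lesssim\sqrt Kn^2/m$. This proves (D).

### 6.5 The effect of the bias: condition (E)

Again $m>m_3$. For symmetric $B\in\mathfrak B$ with $|B|\le1$, the same expansion and (5) give, before correction,
$$\begin{aligned}
T_1'(B)-T_1(B)={}&\operatorname{tr}(JM_{PP})+\operatorname{tr}(Re_jR^TM_{ii}+R^Te_iRM_{jj})-\operatorname{tr}B(e_i+e_j)\\
&+O_\lesssim(w_{ij}\|M_{ij}\|+\omega^2+1/m),
\end{aligned}$$
where $M=EBE$. The error has mean $O_\prec(\nu/m)$, and the whole increment has rms $O_\prec(\kappa^2)$.

Define a symmetric $Y\in\mathfrak B$ by
$$\operatorname{tr}(BY)=\frac1n\sum_bT_3\big(B,b,(\mathcal Ab)^T\big),$$
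where $b$ runs over an orthonormal basis of $\mathfrak B$. Then $|Y|\lesssim1$.

For an orthonormal basis of $\operatorname{End}V$, one has $\operatorname{tr}N\operatorname{tr}N'=\sum_b\operatorname{tr}(NbN'b^T)$. Since $\mathcal A$ vanishes on $\mathfrak B^\perp$, it follows that the uniform mean of $\psi\operatorname{tr}(JM_{PP})$ is $2nm^{-2}\operatorname{tr}(BY)$. Using (10), we obtain
$$(m-2)\,\mathbb E(x'-x)=2L\mathcal Ax+\mathbf 1_{\rm window}\big(-2\xi Y+n^{0.003}x_-\big)+O_\prec\Big(\frac{\nu+\beta^2}m\Big).\tag{17}$$

The next lemma shows that the bias acts in every positive direction in which $x$ can grow.

**Lemma 8.** *In the control window, if $B\in\mathfrak B$, $B\ge0$ and $|B|\le1$, then*
$$\operatorname{tr}(BY)\ge C_0^{-1}D^{-1/2}|UB|^3-O_\lesssim(n^{-0.002}).$$

*Proof.* For $F\in\mathfrak B$, (H1) gives $\operatorname{tr}((1+E_0)F(1+E_0)F^T)\ge C_0^{-2}n|F|^2$. The terms linear in $E_0$ are $O_\lesssim(n^{0.36}|F|^2)$, so $L_0\ge-1+\frac12C_0^{-2}$. Consequently
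$$|(1-L_0)F|^2\le C\big(|F|^2-|L_0F|^2\big).\tag{18}$$
By the definition of $U$, both $(1-\mathcal AL_0)U$ and $(1-L_0\mathcal A)U^*$ have norm at most $2\rho$. Apply (18) to $F=Ub$ and to $F=\mathcal AU^*b$. In each case $|L_0F|\ge|F|-2\rho|b|$. We obtain
$$\|(1-L_0)U\|+\|U(1-\mathcal A)\|=O(\sqrt\rho)=O(n^{-0.12}).$$
Put $\tilde B=UB\ge0$. By (D),
$$\operatorname{tr}(BY)=\frac1n\sum_bT_3^0\big(\tilde B,Ub,(Ub)^T\big)+O_\lesssim(n^{-0.002}).$$

For $F=Ub$, consider
$$N(F)=\frac1n\operatorname{tr}\big[(E_0-1)\tilde B(E_0-1)F(1+E_0)F^T\big].$$
Expand in powers of $E_0$. The linear terms are negligible. Since $L_0$ nearly fixes $\tilde B$, $F$ and $F^T$, the three quadratic terms equal $+1,-1,-1$ times $\operatorname{tr}(\tilde BFF^T)$, up to $O_\lesssim(n^{-0.12})$. They cancel the constant term. Thus
$$N(F)=n^{-1}T_3^0(\tilde B,F,F^T)+O_\lesssim(n^{-0.12}).$$
On the other hand, $1+E_0\ge C_0^{-1}$ gives
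$$N(F)\ge C_0^{-1}\operatorname{tr}(\tilde BFF^T)-O_\lesssim(n^{-0.64}).$$
Choose the basis to contain $B/|B|$. Then $\sum_b(Ub)(Ub)^T\ge\tilde B^2$. Since $\operatorname{tr}\tilde B^3\ge D^{-1/2}|\tilde B|^3$, the lemma follows. ∎

Outside the window, (17) shows that $Z=mx$ satisfies
$$\mathbb EZ'=(1-h+hL\mathcal A)Z+O_\prec(\nu/m).$$
By (13), $|Z|\prec|Z_{\rm start}|+\nu$ on each of the two uncontrolled ranges. In particular $|mx|\prec n^{0.36}$ for $m\ge m_1$, and $|x|\prec n^{-0.4}$ at $m_1$.

Inside the window, put $t=|Ux_+|/|x|$, with $t=0$ if $x=0$. Since $\bar L=L_0U$ is self-adjoint,
$$\operatorname{tr}(x\,L\mathcal Ax)\le\big(t+O(n^{-0.003})\big)|x|^2+|x||x_-|.$$
Lemma 8, applied to $x_+/|x|$, gives
$$\operatorname{tr}(xY)\ge n^{-o(1)}t^3|x|-O_\lesssim(n^{-0.002}|x|+|x_-|).$$

Take the inner product of (17) with $x$. By (E), $\xi\ge n^{0.0005}|x|$. So the bias outweighs the growth term $2t|x|^2$ unless $t\le n^{-0.0002}$. The terms involving $x_-$ total at most
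$$n^{o(1)}\xi|x_-|-n^{0.003}|x_-|^2\le n^{-0.801+o(1)}.$$
The remaining errors are $O(n^{-0.003}|x|^2)+O_\prec(n^{-0.4}|x|)$. Also $\mathbb E|x'-x|^2\prec n^{-0.8}/m$. Therefore
$$\mathbb E|x'|^2\le\Big(1+\frac C{m\log n}\Big)|x|^2+O_\prec(n^{-0.8}/m).$$
By (12), $|x|\prec n^{-0.4}$ throughout the window.

After the window, $|mx|\prec n^{0.3}+\nu\prec\nu$. Hence $|x|\sqrt m\prec\nu/\sqrt m=O(n^{-0.0125})$. These bounds prove (E).

### 6.6 The last phase: condition (F)

Let $m\le m_3$ and $T=\operatorname{tr}E^2$. The matrix $E'$ is a compression of $E^\sharp_{S'S'}$. Expanding the square of the latter gives
$$T'\le T-2r_i-2r_j+|E_{PP}|^2+2\operatorname{tr}\big(G(E^3)_{PP}\big)+O_\lesssim\big(r_ir_j+\zeta(r_i+r_j)\big).$$
By (11), the cubic term has mean $O_\prec(\eta\theta T/m)$. By (F), the last term has mean $o(T/m)$. Thus
$$\mathbb ET'\le T-\frac{3.9\,T-2.1\sum_a|e_a|^2}{m}.\tag{19}$$

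At $m_3$, condition (D) gives $T\lesssim n^{0.672}$. Use $\sum_a|e_a|^2\le K$ in (19), and apply (12) to $T/m^{1.9}$. This gives
$$T\lesssim n^{0.672}(m/m_3)^{1.9}+K.$$
This proves (F), so the process reaches $m_5$ with probability $1-o(1)$. It also shows that $T\lesssim K$ at $m_4$.

From $m_4$ onwards, use instead $\sum_a|e_a|^2\le T$, and apply (12) to $T/m^{0.8}$. At $m_5$ we obtain $T\lesssim Kn^{-0.04}$, so $T<1$.

Hence $\|E\|<1$ and $\mathfrak h_E\ge0$ at the final state. Applying Lemma 6 backwards along the chosen pairs proves Theorem 3, and with it Theorem 1. ∎
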